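\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frake}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sl}{\operatorname{SL}}
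\newcommand{\Orth}{\operatorname{O}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Heights of special cycles]{Heights of special cycles and arithmetic volumes for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

On the moduli space of elliptic curves over $\Z$, consider the bundle of modular forms of weight one with the metric $\|f(\tau)\|^2=|f(\tau)|^2\,4\pi\Im(\tau)$. Bost and K\"uhn found (see \cite{Kue}, \cite{Bos}) that its arithmetic self-intersection number divided by its degree equals
\begin{equation}\label{bk}
-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12 .
\end{equation}
Kudla conjectured that this is the first case of a general law for the group $\Orth(n,2)$ (see \cite{Ku1}, \cite{Ku2}). The degrees of special cycles are Fourier coefficients of Siegel Eisenstein series, and their heights should be given by the derivatives of these coefficients. The integrals of logarithms of modular forms studied by Bruinier in \cite{Br} are the archimedean terms of such heights.

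In arbitrary dimension the conjectured formula has been known only modulo rational multiples of the logarithms of the bad primes \cite{Ho}. In this paper we prove it as an identity of real numbers, for all positive definite indices in the range of Weil's convergence criterion. As a consequence we obtain the exact arithmetic volume of the modular variety of every primitive even lattice of signature $(d,2)$ with $d\geq 2$.

\medskip

To state the results we need some notation. Let $(\Lambda,Q)$ be the even unimodular lattice of signature $(n,2)$, where $n\equiv 2\pmod 8$, with bilinear form $(x,x)=2Q(x)$. Put $V=\Lambda\otimes\Q$, $G=\GSpin(V)$, $\kappa=1+n/2$, and
\[
\calK=\{[z]\in \mathbb{P}(V_\C);\quad (z,z)=0,\quad (z,\bar z)<0\}.
\]
The Shimura variety of $(G,\calK)$ of level one has a smooth model $\calM$ over $\Z$ (\cite{Ki}, \cite{KM}). We equip the bundle $\omega$ of modular forms of weight one on $\calM$ with the Petersson metric $\|z\|^2=|(z,\bar z)|$, and write $\Omega$ for its Chern form.

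Let $P$ be a positive definite even lattice of rank $r$, and let $T$ be one half of a Gram matrix of $P$. The {\em special cycle} $\calZ(P)\to\calM$ classifies the isometric embeddings of $P$ into the lattice of special endomorphisms of the Kuga-Satake abelian scheme. Its generic fiber has dimension $d=n-r$, and we put $\vol(\calZ(P))=\int_{\calZ(P)(\C)}\Omega^d$. Since $\calZ(P)$ may have vertical components of too large dimension, one replaces its fundamental class by the class $\calC(P)$ obtained by intersecting $r$ special divisors, as in \cite{HM2}. We write $\hgt(\calC(P))$ for its {\em height} with respect to $\omega$. It is defined in section \ref{sect3}, using only the Baily-Borel compactification. For $P=0$ we get the {\em arithmetic volume} $\hgt(\calM)$, and we put $h_n=\hgt(\calM)/\vol(\calM)$.

For large even $s$, the $T$-th Fourier coefficient of the Siegel Eisenstein series of degree $r$ and weight $s$ is $(-1)^{rs/2}a(P,s)$, where
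\begin{equation}\label{defa}
a(P,s)=\frac{(2\pi)^{rs}(\det T)^{s-(r+1)/2}}{(4\pi)^{r(r-1)/4}\prod_{j=0}^{r-1}\Gamma(s-j/2)}\; b(T,s).
\end{equation}
Here $b(T,s)=\prod_p b_p(T,s)$ is the Siegel series. Its local factor is a polynomial in $p^{-s}$ with rational coefficients, whose value at an integer $s$ is the density of representations of $P$ by $s$ hyperbolic planes over $\Z_p$. The product is holomorphic for $\Re(s)>1+r/2$. If $r\leq n-2$, the Siegel-Weil formula gives (see \cite{Ku2}, \cite{Ho})
\begin{equation}\label{deg}
\vol(\calZ(P))=a(P,\kappa)\vol(\calM).
\end{equation}
Let $H(x)=\Gamma'(x+1)/\Gamma(x+1)+\gamma$ be the function interpolating the harmonic numbers. In section \ref{sect5} we prove the arithmetic counterpart of \eqref{deg}.

\begin{thm}\label{main}
For every positive definite even lattice $P$ of rank $r\leq n-2$,
\[
\frac{\hgt(\calC(P))}{\vol(\calM)}=a'(P,\kappa)+a(P,\kappa)\Bigg(h_n-\frac12\log\det T+\frac12\sum_{j=0}^{r-1}H\Big(\frac{n-j}{2}\Big)\Bigg).
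\]
\end{thm}

There is no condition on $P$ at any prime. H\"ormann \cite{Ho} proved such a formula modulo rational multiples of $\log 2$ and of $\log p$ for the primes $p$ at which the discriminant group of $P$ is not cyclic. For a general lattice in place of $\Lambda$ he also has to discard the primes dividing its discriminant. Our restriction to unimodular $\Lambda$ is harmless in this respect. The modular variety of any maximal lattice is the generic fiber of some $\calZ(P_0)$, and its special cycles are the $\calZ(P)$ for which $P$ contains $P_0$ primitively.

Kudla's full conjecture also involves Green currents and indices $T$ which are not positive definite. We do not consider these here; for compact Shimura varieties the contribution of the Green currents is computed in \cite{GS}. Nor do we treat the ranks $r\geq n-1$, for which the theta integral diverges. For $r=n+1$ see \cite{LZ}.

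Call an even lattice {\em primitive} if its bilinear form is not divisible by any prime. For even $k\geq2$ put
\[
\xi(k)=\frac{\zeta'(1-k)}{\zeta(1-k)}+\frac12H(k-1).
\]
For a finite abelian group $A$ let $\operatorname{moeb}(A)$ be the M\"obius function of its lattice of subgroups. In section \ref{sect6} we deduce:

\begin{thm}\label{volume}
a) We have $h_n=-\xi(\kappa)-2\sum_{i=1}^{n/2}\xi(2i)$.

b) Let $L$ be a primitive even lattice of signature $(d,2)$ with $d\geq 2$. Embed it as a direct summand of the $\Z$-module $\Lambda$, for some $n$, and put $P=L^\perp$. The Shimura variety of the discriminant kernel of $L$ is open and closed in $\calZ(P)_\Q$, and its Zariski closure $\calX_L$ has arithmetic volume
\[
\hgt(\calX_L)=\sum_{R}\operatorname{moeb}(R/P)\,\hgt(\calC(R)).
\]
Here $R$ runs through the even overlattices of $P$, and each term is given by Theorem~\ref{main}.
\end{thm}

For example, the modular variety of polarized K3 surfaces of degree $2t$, with $t$ squarefree, satisfies (Corollary \ref{k3})
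\[
\frac{\hgt(\calX_L)}{\vol(\calX_L)}=-2\sum_{i=1}^{10}\xi(2i)+\frac12\sum_{p\mid t}\frac{p^{10}-1}{p^{10}+1}\log p .
\]
In \cite{Ho} arithmetic volumes are determined up to the logarithms of $2$ and of the primes whose square divides the discriminant. In small dimension there are results for Shimura curves \cite{KRY}, Hilbert modular surfaces \cite{BBK}, and the Siegel threefold \cite{JP}. The unitary analogue is treated in \cite{BH} and \cite{Gu}.

As in \cite{BBK} and \cite{Ho}, the proof is an induction by means of Borcherds products. The difficulty is that $\calZ(P)$ has arbitrarily bad reduction. We therefore use Borcherds products only on the smooth stacks $\calM$, where their divisors are known by Howard and Madapusi Pera \cite{HM1}, and restrict them to $\calZ(P)$. This produces vertical terms along the crossings of the components of $\calZ(P)$. We compute them by linkage of complete intersections (Lemma \ref{link}), and they turn out to account for the term $\log\det T$. A single $P$ yields too few relations to determine the heights in the next codimension. But the heights only depend on the genus of $P$, and by varying $P$ in its genus, after adding copies of $E_8$, we find that the errors in Theorem \ref{main} are the coefficients of a cusp form. The linear independence of the logarithms of the primes then forces this form to vanish. No explicit formula for the local densities at the bad primes is needed.

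\section{Preliminaries}\label{sect2}

We use intersection theory with rational coefficients on Deligne-Mumford stacks \cite{Vi}. Degrees and integrals are taken in the orbifold sense, and cycles are graded by absolute dimension. The letters $P$ and $R$ denote positive definite even lattices, and $R\supset P$ means that $R$ is an overlattice of finite index. We write $P^\vee$ for the dual lattice. For an isotropic $\nu\in P^\vee/P$ we put $P_\nu=P+\Z\nu$. If $\mu=y+P\in P^\vee/P$ and $m>0$ satisfy $m+Q(y)\in\Z$, we put
\[
P(m,\mu)=P+\Z(y+e),\qquad\text{where $e\perp P$ and $Q(e)=m$.}
\]
Every positive definite even lattice of rank $r+1$ is of this form.

The following facts can be found in \cite[\S6]{HM1} and \cite[\S2]{HM2}. The special endomorphisms of the Kuga-Satake scheme $A$ over a connected $\calM$-scheme form a positive definite even lattice $V(A)$, which is saturated in $\operatorname{End}(A)$. The map $\calZ(P)\to\calM$ is finite and unramified. If $P=\Z x$ with $Q(x)=j$, we get the special divisor $\calZ(j)$. Its branches at a geometric point are the deformation loci $\calZ(x)$ of the $x\in V(A)$ with $Q(x)=j$, and each is defined by one equation. There is a canonical isomorphism
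\begin{equation}\label{adj}
\calO(\calZ(x))|_{\calZ(x)}\cong\omega^{-1}|_{\calZ(x)}
\end{equation}
(see also \cite{AGHM}). Over $\C$ it is induced by the section $z\mapsto (x,z)$ of $\omega^{-1}$, whose divisor is $\calZ(x)$.

From now on $r\leq n-2$. Then $P$ embeds into $V$, and hence into a maximal lattice of $V$, which is isomorphic to $\Lambda$. So $a(P,\kappa)$ is a positive rational number by \eqref{deg}. Fix $P\subset V$, let $G_P\subset G$ be its pointwise stabilizer, and let $\calK_P\subset\calK$ be the subdomain orthogonal to $P$. If $K\subset G(\A_f)$ is the level subgroup, then
\begin{equation}\label{unif}
\calZ(P)(\C)=G_P(\Q)\bs \calK_P\times\{g\in G(\A_f);\ P\subset g\widehat\Lambda\}/K .
\end{equation}
In particular $\calZ(P)_\Q$ is smooth. It is the disjoint union over $R\supset P$ of the open and closed substacks $Z^*(R)$ on which $R$ is the saturation of $P$ in $V(A)$.

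The next lemma rests on an argument of Ogus \cite{Og}; compare \cite[\S7]{HM1} and \cite[\S3]{HM2}.

\begin{lem}\label{flat}
If $P^\vee/P$ can be generated by $d+1$ elements, then $\calZ(P)$ is a flat local complete intersection over $\Z$. If $P$ is unimodular, it is smooth over $\Z$.
\end{lem}

\begin{proof}
Let $\omega=F^1\subset F^0=(F^1)^\perp\subset V_{dR}$ be the Hodge filtration. The Kodaira-Spencer map identifies the relative tangent bundle of $\calM$ with $\operatorname{Hom}(F^1,F^0/F^1)$. A special endomorphism $x$ defines a horizontal section of $F^0$, and the tangent space of $\calZ(x)$ consists of the maps with image orthogonal to $x$ (see \cite{MP1}, \cite{KM}). If $P$ is unimodular, then $P\otimes k$ injects into $F^0/F^1$ at every point with residue field $k$. This gives the second assertion.

As $\calZ(P)$ is locally defined by $r$ equations, it remains to show that each component $C$ of $\calZ(P)_{\F_p}$ has dimension $\leq d$. Take a geometric generic point of $C$, with field $k$, and let $S$ be the saturation of $P$ in $V(A)$ at this point. It extends over a smooth \'etale open of $C_{red}$. Let $K_0\subset K_1$ be the kernels of the maps from $S\otimes k$ to $V_{dR}$ and to $F^0/F^1$. The crystalline Frobenius induces a semilinear injection of $F^0/F^1$ into the quotient of $V_{dR}$ by the first step of the conjugate filtration, and it fixes the classes of special endomorphisms. Hence $K_0\subset\sigma(K_1)$, where $\sigma$ is the Frobenius of $k$.

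Suppose that $F^1$ is not in the image of $S\otimes k$. Then $K_0=K_1$, so this space is defined over $\F_p$. An endomorphism which vanishes on de Rham cohomology is divisible by $p$. As $S$ is saturated, we get $K_1=0$ and $\dim C\leq n-r=d$. Otherwise $F^1$, being orthogonal to $S$, lies in the span of the radical of $S/pS$. The group $S^\vee/S$ is a subquotient of $P^\vee/P$, so this span is a horizontal subspace of dimension $\leq d+1$. The injectivity of the Kodaira-Spencer map again gives $\dim C\leq d$.
\end{proof}

Let $E$ be a sum of copies of $E_8$. We mark the objects attached to $\Lambda^+=\Lambda\oplus E$ by a plus sign. There is a finite unramified map $\iota:\calM\to\calM^+$ respecting $\omega$, and $V(\iota^*A^+)=V(A)\oplus E$. The induced map $\calM\to\calZ^+(E)$ is an isomorphism over $\Q$ by \eqref{unif}, and therefore over $\Z$, because the target is smooth.

Choose $E$ so large that Lemma \ref{flat} applies to $\calZ^+(P)$. The stack $\calZ(P)$ is open and closed in $\calM\times_{\calM^+}\calZ^+(P)$. We define
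\[
\calC(P)\in \operatorname{CH}_{d+1}(\calZ(P))
\]
as the corresponding part of the refined pull back $\iota^![\calZ^+(P)]$.

For $y\in P^\vee$ and $j>0$, let $D_{y,j}$ be the pull back to $\calZ(P)$ of the sum of those branches $\calZ(x)$ of $\calZ(j)$ for which the projection of $x$ to $P\otimes\Q$ is $y$. It is a pseudo-divisor, given by a line bundle with a section, and the pull back of $\calZ(j)$ is $\sum_{Q(y)\leq j}D_{y,j}$. If $m=j-Q(y)>0$, then after push forward to the support of $D_{y,j}$ we have
\begin{equation}\label{cut}
D_{y,j}\cdot\calC(P)=\calC(P(m,y+P)).
\end{equation}
Indeed, for large $E$ this is a proper intersection on $\calM^+$, and $\iota^!$ commutes with pseudo-divisors. By induction, $\calC(P)$ is the intersection product of the $r$ divisors belonging to any basis of $P$. So it is independent of $E$, it equals $[\calZ(P)]$ in the situation of Lemma \ref{flat}, and
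\begin{equation}\label{stab}
\calC^+(P\oplus E)=\calC(P)\qquad\text{for every $E$.}
\end{equation}
If $j=Q(y)$, we write $D_y$ for $D_{y,j}$. Its support is $\calZ(P+\Z y)$.

Again for large $E$, let $\calY^+(R)$ be the Zariski closure of $Z^{+*}(R)$, and let $\calY(R)\subset\calZ(R)$ be its inverse image. The generic fiber of $\calY(R)$ is $Z^*(R)$. We denote by $\calC^*(R)\in\operatorname{CH}_{d+1}(\calY(R))$ the corresponding part of $\iota^![\calY^+(R)]$. Since $\calZ^+(P)$ is flat with reduced generic fiber,
\begin{equation}\label{primdec}
\calC(P)=\sum_{R\supset P}\calC^*(R).
\end{equation}

We turn to Eisenstein series. In analogy with \eqref{primdec} we define $a^*(R,s)$ by $a(P,s)=\sum_{R\supset P}a^*(R,s)$. Then $\vol(Z^*(R))=a^*(R,\kappa)\vol(\calM)$. Let
\[
\Theta_R=\sum_{y\in R^\vee}q^{Q(y)}\frake_{y+R}\qquad (q=e^{2\pi i\tau},\ v=\Im(\tau))
\]
be the theta series of $R$, and $\rho_R$ the Weil representation with which it transforms. For an even integer $s$ with $k=s-r/2>2$, let $E_R(\tau,\sigma)=\sum_\alpha (v^\sigma\frake_0)|_k\alpha$ be the Eisenstein series of weight $k$ for the dual of $\rho_R$. Here and below, $\alpha$ runs through $\Sl_2(\Z)$ modulo the stabilizer of $\infty$. For $m>0$ the $(m,\mu)$-th Fourier coefficient of $E_R$ is the product of a Whittaker function and the value at $t=k+2\sigma$ of a Dirichlet series $\zeta_R(m,\mu,t)$. The latter is independent of $s$ and converges absolutely for $\Re(t)>2$ (see \cite{BK}, \cite{Ku1}). We normalize it so that the coefficient of $q^m\frake_\mu$ tends to
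\begin{equation}\label{limit}
(-1)^{s/2}\,\frac{2^k\pi^{k+\sigma}m^{k+\sigma-1}}{\Gamma(k+\sigma)}\,\zeta_R(m,\mu,k+2\sigma)
\end{equation}
as $v\to\infty$. The convergence is locally uniform in $\sigma$. In particular
\begin{gather*}
E_R(\tau,0)=\frake_0+(-1)^{s/2}\sum_{m>0,\,\mu}e_R(m,\mu,s)\,q^m\frake_\mu,\\
e_R(m,\mu,s)=\frac{(2\pi)^km^{k-1}}{\Gamma(k)}\,\zeta_R(m,\mu,k).
\end{gather*}
The last formula defines $e_R$ for all $s$ with $\Re(s)>2+r/2$. If $R\supset P$ and $\mu\in P^\vee/P$, we understand $e_R(m,\mu,s)$ to be $0$ unless $\mu\subset R^\vee$.

\begin{lem}\label{rec}
For $\Re(s)>2+r/2$ we have
\[
a(P(m,\mu),s)=\sum_{R\supset P}a^*(R,s)\,e_R(m,\mu,s).
\]
Moreover, if $E$ has rank $8l$, then $a(P\oplus E,s+4l)=a(E,s+4l)\,a(P,s)$.
\end{lem}

\begin{proof}
Let $s$ be a large multiple of $4$. By Siegel's theorem, $a(P,s)$ is the mean number of embeddings of $P$ into a positive definite even unimodular lattice $U$ of rank $2s$. So $a^*(R,s)$ is the mean number of embeddings of $R$ with saturated image. To give $U$ with such an embedding is the same as to give the complement $N$ together with an anti-isometry $R^\vee/R\to N^\vee/N$ \cite{Ni}. The extensions of $P\to U$ to $P(m,\mu)$ then correspond to the vectors of norm $m$ in the coset of $N$ belonging to $\mu$. By the Siegel-Weil formula their mean number is $e_R(m,\mu,s)$. This proves the first identity for these $s$. The second follows in the same way, as the complement of $E$ is unimodular. After removing the common gamma factors and powers of $\pi$, both are identities of Dirichlet series. Hence they hold for all $s$.
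\end{proof}

\section{Heights on the Baily-Borel compactification}\label{sect3}

By \cite{MP2}, the coarse space of $\calM$ has a normal projective compactification $\calM^*$ over $\Z$ whose complex fiber is the Baily-Borel compactification. The bundle $\omega$ extends to an ample $\Q$-line bundle, and all fibers of the boundary have dimension $\leq 1$. The map $\iota$ extends to the compactifications, and so do the prime-to-$p$ Hecke correspondences over $\Z_{(p)}$.

Let $W$ be an integral stack of dimension $d+1$ which is finite over $\calM$, and let $W^*$ be the normalization of $\calM^*$ in it. If $W$ lies in characteristic $p$, we put $\hgt(W)=(\omega^{d+1}\cdot W^*)\log p$. For $d\geq1$ this factors through $\operatorname{CH}_{d+1}(\calM_{\F_p})$, because the boundary supports no cycle of that dimension.

If $W$ is horizontal, we always assume that $W(\C)$ is a finite union of arithmetic quotients of domains $\calK_P$. Choose modular forms $s_0,\dots,s_N$ of some weight $w$ without common zero on $W^*(\C)$, and put $\varphi=\frac1w\log\sum\|s_i\|^2$. Then $\|\cdot\|_0^2=\|\cdot\|^2e^{-\varphi}$ is a Fubini-Study metric on $\omega$, with Chern form $\Omega_0=\Omega+dd^c\varphi$. Let $\hgt_0(W)$ be the usual height of $W^*$ for this metric \cite{BGS}. We define
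\begin{equation}\label{defht}
\hgt(W)=\hgt_0(W)-\frac12\sum_{i=0}^d\int_{W(\C)}\varphi\;\Omega_0^i\,\Omega^{d-i}.
\end{equation}
This is the standard extension of heights to metrics of finite energy (see \cite{Bos} for curves, and \cite{BF}, \cite{BuK}).

\begin{lem}\label{ind}
a) The integrals in \eqref{defht} converge, $\hgt(W)$ does not depend on the $s_i$, and $\int_{W(\C)}\Omega^d$ is the degree of $\omega$ on $W^*_\Q$.

b) Let $d\geq3$, and let $\Psi\neq0$ be a rational section of $\omega^k$ on $W$ whose divisor on $W(\C)$ is supported on special divisors. Then
\[
k\hgt(W)=\hgt(\div\Psi)-\int_{W(\C)}\log\|\Psi\|\;\Omega^d .
\]
\end{lem}

\begin{proof}
We may compute on a cover of neat level. Near a boundary point we use a tube domain, with variable $Z=X+iY$. There the $s_i$ are bounded holomorphic functions, $\sum|s_i|^2$ is bounded away from $0$, and
\[
\varphi=\log|4Q(Y)|+\frac1w\log\sum|s_i(Z)|^2 .
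\]
By \cite{Bor}, the invariant balls of a fixed small radius around the points of a smaller neighborhood stay in the given one. The form $d\log|Q(Y)|$ has constant length. Cauchy's estimates therefore show that $d\varphi$ and $dd^c\varphi$ are bounded with respect to $\Omega$. Furthermore, $\varphi$ tends to $\infty$ at the boundary, and it is integrable because it grows logarithmically on Siegel sets.

Let $\chi$ be a smooth function on $\R$ with compact support which is $1$ near $0$, and put $\varphi_t=\varphi\,\chi(\varphi/t)$. These functions have compact support, $\varphi_t\ll|\varphi|$, and $dd^c\varphi_t$ is bounded uniformly for $t\geq1$. On any compact set $\varphi_t=\varphi$ for large $t$. Let $S$ be a closed bounded $(d-1,d-1)$-form, and let $\tilde\varphi$ belong to a second choice of the $s_i$. Stokes' theorem for $\varphi_t$ and dominated convergence give
\[
\int dd^c\varphi\; S=0,\qquad \int\tilde\varphi\,dd^c\varphi\;S=\int\varphi\,dd^c\tilde\varphi\;S .
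\]
The first identity implies $\int\Omega^d=\int\Omega_0^d$. The second is the symmetry from which the cocycle property of the sum in \eqref{defht} follows. Since the same sum describes the change of $\hgt_0$ between two Fubini-Study metrics, we obtain (a).

For (b) put $u=\log\|\Psi\|_0^2=\log\|\Psi\|^2-k\varphi$. This function is integrable by \cite[Theorem 2]{Br}, as $d\geq3$. We apply the Poincar\'e-Lelong formula to the test form $\varphi_tS$ and let $t\to\infty$. The result is
\[
\int u\,(\Omega_0-\Omega)\,S=\int_{\div\Psi}\varphi\,S-k\int\varphi\,\Omega_0\,S .
\]
The boundary of $W^*$ has dimension $\leq2<d$ and so contains no divisor. Hence $k\hgt_0(W)=\hgt_0(\div\Psi)-\frac12\int u\,\Omega_0^d$. Combining this with the sum of the above identities for $S=\Omega_0^i\,\Omega^{d-1-i}$, $0\leq i<d$, we get the assertion.
\end{proof}

Note that $\hgt$ is well defined on $\operatorname{CH}_{d+1}(\calZ(P))$, since all substacks of $\calZ(P)$ of dimension $d+2$ are vertical.

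\begin{rem*}
The test forms $\chi(\varphi/t)\,\Omega^{d-1}$ show in the same way that the degree formula \cite[Theorem 1]{Br} holds in dimension $3$ without a hypothesis on the Witt rank. This answers a question raised there.
\end{rem*}

\section{The relation given by a Borcherds product}\label{sect4}

Write $B(P)$ for the right hand side of Theorem \ref{main}, and define the error $\delta(P)$ by
\[
\hgt(\calC(P))/\vol(\calM)=B(P)+a(P,\kappa)\,\delta(P).
\]
From here on we omit the argument $s=\kappa$ in $a$, $a^*$, $e_R$, and their derivatives.

\begin{prop}\label{rel}
Let $r\leq n-3$. Let $F=\sum c_F(j)q^j$ be a weakly holomorphic modular form of weight $1-n/2$ for $\Sl_2(\Z)$ with integral coefficients, and write $F\,\Theta_P=\sum c(m,\mu)q^m\frake_\mu$. Then
\[
\sum_{m>0,\,\mu}c(-m,\mu)\,a(P(m,\mu))\,\eps(P(m,\mu))=\sum_{\nu}c(0,\nu)\,a(P_\nu)\,\eps(P_\nu)
\]
holds both for $\eps=1$ and for $\eps=\delta$.
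\end{prop}

\begin{proof}
For $R\supset P$ put $k(R)=\sum_{y\in R}c_F(-Q(y))=\sum_{\nu\in R/P}c(0,\nu)$. The pairing of $F\,\Theta_R$ with $E_R(\tau,0)$ has weight $2$, so its constant term vanishes. As $\kappa/2$ is odd, this says
\begin{equation}\label{res}
\sum_{m>0,\,\mu}c(-m,\mu)\,e_R(m,\mu)=k(R).
\end{equation}
This holds whether or not $Z^*(R)$ is empty. Multiplying by $a^*(R)$ and summing over $R$, we get the case $\eps=1$ from Lemma \ref{rec}.

Let $\Phi(F)$ be the regularized theta lift of $F$ \cite{Bo1}. By \cite[Theorem A]{HM1}, after replacing $F$ by a multiple, there is a rational section $\Psi$ of $\omega^{c_F(0)}$ on $\calM$ with
\[
\div\Psi=\sum_{j>0}c_F(-j)\calZ(j),\qquad -\log\|\Psi\|^2=\Phi(F)-c_F(0)\log(4\pi e^\gamma).
\]
(The square of the metric used in \cite{HM1} is ours divided by $4\pi e^\gamma$.) We view $\Psi$ as an isomorphism of line bundles and pull it back to $\calY(R)$. For $0\neq y\in R$ the line bundle of $D_y$ is $\omega^{-1}$ by \eqref{adj}. We obtain an isomorphism
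\begin{equation}\label{iso}
\omega^{k(R)}\cong\calO(D_R),\qquad D_R=\sum_{j>Q(y)}c_F(-j)D_{y,j}+\sum_{y\notin R}c_F(-Q(y))D_y .
\end{equation}
The support of $D_R$ contains no component of $Z^*(R)$, and the second sum is vertical on $\calY(R)$. So \eqref{iso} defines a rational section $\Psi_R$ of $\omega^{k(R)}$ on $Z^*(R)$. Analytically it is the restriction of $\Psi\prod_{0\neq y\in R}(y,z)^{-c_F(-Q(y))}$, as in the embedding trick of \cite{Bo1} and \cite{HM1}. We represent $\calC^*(R)$ by a cycle. Lemma \ref{ind}b for its horizontal components and \eqref{iso} for its vertical components give
\begin{equation}\label{step}
k(R)\hgt(\calC^*(R))=\hgt(D_R\cdot\calC^*(R))-\int_{Z^*(R)(\C)}\log\|\Psi_R\|\;\Omega^d .
\end{equation}

We now compute the integral. A vector $0\neq y\in R$ contributes to $\Phi(F)$ the term
\[
c_F(-Q(y))\int_1^\infty e^{-tv}\,\frac{dv}{v},\qquad t=\frac{4\pi|(y,z)|^2}{|(z,\bar z)|}.
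\]
The integral is $-\log(e^\gamma t)+o(1)$ as $t\to0$, and its regularized value at $t=0$ is $0$. The rest of $\Phi(F)$ is continuous near a general point of $\calK_R$. On $\calK_R$ the Siegel theta function of $\Lambda$ is the pairing of $\Theta_R$ with the Siegel theta function of $R^\perp$. Therefore
\[
-\log\|\Psi_R\|^2=\Phi(F\,\Theta_R)-k(R)\log(4\pi e^\gamma),
\]
where now the theta lift is taken for $R^\perp$. As $d\geq3$, the main theorem of \cite{Ku1} (see also \cite{BK}) applies to the Shimura varieties which make up $Z^*(R)$. It states that the mean value of $\Phi(F\,\Theta_R)$ is the sum over $m>0$ and $\mu$ of $c(-m,\mu)$ times the derivative of \eqref{limit} at $\sigma=0$. (The variable used in \cite{Ku1} is $d/2+2\sigma$.) For $k=1+d/2$ this derivative is
\[
-2e_R'(m,\mu)+\big(\log(4\pi m)-\Gamma'(k)/\Gamma(k)\big)\,e_R(m,\mu).
\]
In view of \eqref{res}, the integral in \eqref{step} is equal to $a^*(R)\,I(R)\vol(\calM)$, where
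\[
I(R)=\sum_{m>0,\,\mu}c(-m,\mu)\Big(e'_R(m,\mu)+\tfrac12\big(H(d/2)-\log m\big)e_R(m,\mu)\Big).
\]

Next we sum \eqref{step} over $R\supset P$. The left hand side and the first part of $D_R$ are evaluated by \eqref{primdec} and \eqref{cut}. For the second part, Lemma \ref{link} below shows that
\[
\sum_{R\not\ni y}\hgt(D_y\cdot\calC^*(R))=\log(\ord\nu)\vol(\calZ(P_\nu)),\qquad \nu=y+P .
\]
Hence the function $J(P)=\hgt(\calC(P))/\vol(\calM)$ satisfies
\begin{multline}\label{both}
\sum_{m>0,\,\mu}c(-m,\mu)\,J(P(m,\mu))\\
=\sum_\nu c(0,\nu)\big(J(P_\nu)-\log(\ord\nu)\,a(P_\nu)\big)+\sum_{R\supset P}a^*(R)\,I(R).
\end{multline}

It remains to check \eqref{both} for $J=B$. Write $B(P)=a'(P)+\beta a(P)$, where $\beta$ is the bracket in Theorem \ref{main}. On passing from $P$ to $P(m,\mu)$, the bracket increases by $\frac12(H(d/2)-\log m)$. We differentiate the first identity of Lemma \ref{rec} and use \eqref{res}. Then the left hand side of \eqref{both} becomes
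\[
\sum_{R\supset P}k(R)\big({a^*}'(R)+\beta a^*(R)\big)+\sum_{R\supset P}a^*(R)\,I(R).
\]
The first sum equals $\sum_\nu c(0,\nu)(a'(P_\nu)+\beta a(P_\nu))$. The determinant of $P$ is $(\ord\nu)^2$ times that of $P_\nu$, so $a'(P_\nu)+\beta a(P_\nu)=B(P_\nu)-\log(\ord\nu)\,a(P_\nu)$. This proves \eqref{both} for $B$. The case $\eps=\delta$ follows by subtraction.
\end{proof}

\begin{lem}\label{link}
Let $0\neq y\in P^\vee$ with $Q(y)\in\Z$, and let $N$ be the order of $\nu=y+P$. Then
\[
\sum_{R\supset P,\; y\notin R}\hgt(D_y\cdot\calC^*(R))=\log(N)\vol(\calZ(P_\nu)).
\]
\end{lem}

\begin{proof}
We first prove, for large $E$, the equality of cycles
\begin{equation}\label{cyc}
\sum_{R\not\ni y}D_y^+\cdot[\calY^+(R)]=\div(N)\cdot[\calZ^+(P_\nu)].
\end{equation}
Both sides are sums of components of fibers of $\calZ^+(P_\nu)$. Let $\calO$ be the strict local ring of $\calM^+$ at the generic point of such a component, and fix a generator $w$ of $\omega$. For $0\neq x\in P_\nu$ choose an equation $f_x\in\calO$ of $\calZ(x)$ which corresponds to $w$ under the dual of \eqref{adj}. Let $f_1,\dots,f_r$ be the equations belonging to a basis of $P_\nu$, and $g_1,\dots,g_r$ those belonging to a basis of $P$. By Lemma \ref{flat} both are regular sequences. They generate ideals $\mathfrak a\supset\mathfrak b$ with $\mathfrak a=\mathfrak b+(f_y)$. The rings $\calO/\mathfrak a$ and $\calO/\mathfrak b$ are one-dimensional, flat over $\Z$, and reduced.

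Write $g_i=\sum u_{ij}f_j$ and $u=\det(u_{ij})$. By Wiebe's theorem (see \cite[\S2.3]{BrH}) we have $(\mathfrak b:\mathfrak a)=\mathfrak b+(u)$. So $\calO/(\mathfrak b,u)$ is the reduced union of those components of $\calO/\mathfrak b$ on which $\mathfrak a$ does not vanish. These are the branches of the $\calY^+(R)$ with $y\notin R$. Thus the multiplicity of the left hand side of \eqref{cyc} is the length of
\[
\calO/(\mathfrak b,u,f_y)=\calO/(\mathfrak a,u).
\]
Over $\C$ we have $f_x\equiv(x,w)$ modulo $f_x^2$. The module $\mathfrak a/\mathfrak a^2$ is free over $\calO/\mathfrak a$ with basis $f_1,\dots,f_r$, and in particular torsion free. It follows that the class of $f_x$ in $\mathfrak a/\mathfrak a^2$ is additive in $x$. Consequently $(u_{ij})$ is congruent modulo $\mathfrak a$ to the matrix of the inclusion $P\subset P_\nu$, and $u\equiv\pm N$. This proves \eqref{cyc}.

We apply $\iota^!$ to \eqref{cyc}, in the Chow group of a finite union of closed fibers, and obtain
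\[
\sum_{R\not\ni y}D_y\cdot\calC^*(R)=\div(N)\cdot\calC(P_\nu).
\]
The vertical components of $\calC(P_\nu)$ contribute nothing to the height of the right hand side, since the line bundle of $\div(N)$ is trivial. For a horizontal component $W$, all fibers of $W^*$ have the same degree, and none has a component in the boundary. By Lemma \ref{ind}a the contribution of $W$ is $\log(N)\int_{W(\C)}\Omega^d$.
\end{proof}

\section{The height formula}\label{sect5}

\begin{proof}[Proof of Theorem \ref{main}]
We show that $\delta=0$ by induction on the rank. In rank $0$ this is the definition of $h_n$. Let $r\leq n-3$, assume that $\delta$ vanishes in rank $r$, and fix $P$ of rank $r$. Put $k=1+d/2$.

Let $E$ be a sum of copies of $E_8$. By \eqref{stab} and the second identity of Lemma \ref{rec}, every $P_1$ of rank $\leq n-2$ satisfies
\[
a(P_1\oplus E,\kappa^+)=a(E,\kappa^+)\,a(P_1),\qquad \delta^+(P_1\oplus E)=\delta(P_1)+\delta^+(E).
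\]
Let $N$ be a lattice in the genus of $P\oplus E$, together with an isometry $N^\vee/N\cong P^\vee/P$. The genus of an even lattice is determined by its signature and its discriminant form \cite{Ni}. Hence $N(m,\mu)$ lies in the genus of $P(m,\mu)\oplus E$, and $N_\nu$ in that of $P_\nu\oplus E$. The function $a$ only depends on the genus, and by Lemma \ref{transfer} below the same is true for $\delta^+$. We now apply Proposition \ref{rel} to $\Lambda^+$ and $N$. The constant $\delta^+(E)$ drops out by the case $\eps=1$, and the $\delta(P_\nu)$ vanish by induction. We find that
\begin{equation}\label{orth}
\sum_{m>0,\,\mu}c(-m,\mu)\,a(P(m,\mu))\,\delta(P(m,\mu))=0
\end{equation}
whenever the $c(m,\mu)$ are the coefficients of a form $F\,\Theta_N$ of weight $2-k$, with $F$ integral.

These forms span the space of all weakly holomorphic forms $f$ of weight $2-k$ for $\rho_P$. In fact, if $\Delta$ is the discriminant function and $t$ is large, then $\Delta^tf$ is a cusp form of weight $r/2+4l$ with $l\geq1$. By Lemma \ref{theta} below, $f$ is a linear combination of forms $\Delta^{-t}\Theta_N$.

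Let $\lambda:\R\to\Q$ be a $\Q$-linear map. The relations \eqref{orth} have rational coefficients, so they remain true with $\lambda\circ\delta$ in place of $\delta$. By Borcherds' modularity criterion \cite[Theorem 3.1]{Bo2}, the series
\[
\sum_{m>0,\,\mu}a(P(m,\mu))\,\lambda\big(\delta(P(m,\mu))\big)\,q^m\frake_\mu
\]
is a cusp form of weight $k$ for the dual of $\rho_P$. Its coefficients are therefore $O(m^{k/2})$.

Fix $m$ and $\mu$, and a prime $\ell$ not dividing $2\det(2T)$. Write $P(m,\mu)=P+\Z x$ and put
\[
P_j=P+\Z\ell^jx=P(\ell^{2j}m,\ell^j\mu).
\]
In formula \eqref{defa} for $a(P_j)$ only the determinant and the density at $\ell$ depend on $j$. The former contributes a factor $\ell^{jd}$. The latter is at least the density of primitive representations of $P_j$ by $\Lambda\otimes\Z_\ell$, which only depends on the Gram matrix modulo $\ell$ and is therefore constant for $j\geq1$. It is positive, because the complement of $P\otimes\Z_\ell$ splits a hyperbolic plane. Thus $a(P_j)\gg\ell^{jd}$.

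Now assume that $\lambda(\log\ell)=0$. Then $\lambda(\delta(P_j))=\lambda(\delta(P_0))$ by Lemma \ref{transfer}, and we obtain
\[
\ell^{jd}\,\lambda(\delta(P_0))\ll\ell^{j(1+d/2)}\qquad(j\to\infty).
\]
Since $d\geq3$, it follows that $\lambda(\delta(P_0))=0$. This holds for all such $\lambda$, so $\delta(P_0)\in\Q\log\ell$. Using two different primes $\ell$ we conclude that $\delta(P(m,\mu))=0$.
\end{proof}

\begin{lem}\label{transfer}
Let $\Sigma$ be a finite, possibly empty, set of primes. Let $P_1$ and $P_2$ have rank $\leq n-2$ and be isometric over $\Z_{(p)}$ for every $p\notin\Sigma$. Then
\[
\delta(P_1)-\delta(P_2)\in\sum_{p\in\Sigma}\Q\log p .
\]
In particular, $\delta(P)$ only depends on the genus of $P$.
\end{lem}

\begin{proof}
Lattices in one genus are isometric over every $\Z_{(p)}$, so the last assertion is the case $\Sigma=\emptyset$. The logarithms of the primes are linearly independent over $\Q$. It therefore suffices to show, for a single prime $p$, that the class of $\delta(P)$ modulo $\mathcal L=\sum_{\ell\neq p}\Q\log\ell$ only depends on $P\otimes\Z_{(p)}$. For $B(P)/a(P)$ this is clear from \eqref{defa}. We have to prove it for $\hgt(\calC(P))/\vol(\calZ(P))$.

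We work over $\Z_{(p)}$ and fix $P\subset V$. Let $\calM_\infty$ be the limit of the covers of $\calM$ given by level structures prime to $p$. The group $G(\A_f^p)$ acts on it, preserving the metrized bundle $\omega$ and the sheaf $V(A)\otimes\Z_{(p)}$. Let $Y\to\calM_\infty$ classify the isometric maps $P\otimes\Z_{(p)}\to V(A)\otimes\Z_{(p)}$ whose \'etale realization away from $p$ is the fixed embedding into $V\otimes\A_f^p$. Then $Y$ only depends on $P\otimes\Z_{(p)}$, and $G_P(\A_f^p)$ acts on it. By Witt's theorem $G(\A_f^p)$ is transitive on the embeddings of $P$ into $V\otimes\A_f^p$. Hence, as in \eqref{unif},
\[
\calZ(P)_{\Z_{(p)}}=\coprod_g Y/K_g,\qquad K_g=G_P(\A_f^p)\cap gK^pg^{-1},
\]
for finitely many $g\in G(\A_f^p)$, and the map $Y/K_g\to\calM$ is induced by the Hecke operator $g$.

Let $K'$ be a small compact open subgroup contained in all $K_g$, for both lattices under comparison. The Hecke operators $g$ also act on the tower over $\calM^+$. They are \'etale, commute with $\iota$, and preserve the deformation loci of $P\otimes\Z_{(p)}$. So the pull back of $\calC(P)$ under the finite \'etale map $Y/K'\to Y/K_g$ depends neither on $g$ nor on the lattice. The same holds for the Baily-Borel compactifications of its components, for $\omega$, and for the metric.

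Modulo $\mathcal L$, a height is determined by these data over $\Z_{(p)}$. Indeed, the choice of the Fubini-Study metric does not matter by Lemma \ref{ind}a, and a change of the model at a prime $\ell$ alters the height by a rational multiple of $\log\ell$. Finally, under a finite \'etale map both height and volume are multiplied by the degree. Thus their quotient modulo $\mathcal L$ is the same for all the pieces $Y/K_g$.
\end{proof}

The last lemma solves a basis problem. For lattices of even rank a result of this kind is due to M\"uller \cite{Mu}. Our proof uses the Poincar\'e square series of Williams \cite{Wi}.

\begin{lem}\label{theta}
Let $l\geq1$ and $w=r/2+4l$. Every cusp form of weight $w$ for $\rho_P$ is a linear combination of theta series $\Theta_N$, where $N$ runs through the positive definite even lattices of rank $2w$ with an isometry $N^\vee/N\cong P^\vee/P$.
\end{lem}

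\begin{proof}
Let $\mathcal V$ be the span of the $\Theta_N$. By the Siegel-Weil formula it contains $\sum_\alpha\frake_0|_w\alpha$.

Let $\mu\in P^\vee/P$ and $0<m\in Q(\mu)+\Z$. If $U$ is a hyperbolic plane, then $(P\oplus U)^\vee$ contains a primitive vector $x$ of norm $m$ in the class $\mu$. Its complement $S_0$ in $P\oplus U$ has signature $(r,1)$. By \cite[Corollary 1.10.2]{Ni} there are positive definite even lattices $S$ of rank $2w-1$ with an isometry $S^\vee/S\cong S_0^\vee/S_0$. We glue such an $S$ in place of $S_0$ to $\Q x\cap(P\oplus U)$. The result is a lattice $N$ as in the lemma, and
\[
\Theta_N=\sum_{\beta\in S_0^\vee/S_0}\Theta_{S,\beta}\;\theta_\beta,\qquad
\theta_\beta=\sum_{\substack{t\in\Q\\ tx+\beta\subset(P\oplus U)^\vee}}q^{t^2m}\,\frake_{tx+\beta}.
\]
The $\theta_\beta$ do not depend on $S$. By the theta transformation formula, the map $(g_\beta)\mapsto\sum g_\beta\theta_\beta$ intertwines the slash operators of weights $w-1/2$ and $w$. Averaging over $S$ replaces $\Theta_S$ by $\sum_\alpha\frake_0|_{w-1/2}\,\alpha$. Hence $\mathcal V$ contains $\sum_\alpha\theta_0|_w\alpha$. Since $x$ is primitive, $\theta_0=\sum_{t\in\Z}q^{t^2m}\frake_{t\mu}$. The double sum over $\alpha$ and $t$ converges absolutely, as $w\geq4$. Removing the term $t=0$, we see that $\mathcal V$ contains the sum over $t\geq1$ of the cuspidal Poincar\'e series of index $(t^2m,t\mu)$.

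If a cusp form with coefficients $c(m,\mu)$ is orthogonal to all these sums, then
\[
\sum_{t\geq1}t^{2-2w}\,c(t^2m,t\mu)=0
\]
for all $m$ and $\mu$. The terms are $O(t^{2-w})$, so M\"obius inversion applies and gives $c(m,\mu)=0$.
\end{proof}

\section{Arithmetic volumes}\label{sect6}

Put $C=\log(2\pi)+\gamma$. By means of \eqref{defa}, Theorem \ref{main} can be rewritten as
\begin{equation}\label{norm}
\frac{\hgt(\calC(P))}{\vol(\calZ(P))}=h_n+\frac{b'(T,\kappa)}{b(T,\kappa)}+\frac12\log\det T+rC-\frac12\sum_{j=0}^{r-1}H\Big(\frac{n-j}2\Big).
\end{equation}
The functional equation of $\zeta(s)$ at an even integer $k\geq2$ and the duplication formula give
\begin{equation}\label{fe}
\frac{\zeta'(k)}{\zeta(k)}=C-\xi(k)-\frac{H(k-1)}2,\qquad H(2x-1)=\log2+\frac{H(x-1)+H(x-\frac12)}2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{volume}]
a) For $n=2$ the stack $\calM$ is the square of the moduli stack of elliptic curves, and $\omega$ is the exterior tensor square of the metrized bundle in \eqref{bk}. We use a product metric in \eqref{defht}. If the curve has height $h$ and degree $v$, then $\calM$ has height $6hv$ and volume $2v^2$. So $h_2=3h/v=-3\xi(2)$, as claimed.

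For $n\geq10$ we apply \eqref{norm} to $P=E_8$. By \eqref{stab} the left hand side is $h_{n-8}$. We have $\det T=2^{-8}$, and the Siegel series of this unimodular form is
\[
b(T,s)=\frac{\zeta(s-4)}{\zeta(s)\prod_{i=1}^4\zeta(2s-2i)}.
\]
On inserting \eqref{fe}, the terms involving $C$, $\log2$, and $H$ cancel, and we are left with
\[
h_{n-8}=h_n+\xi(\kappa)-\xi(\kappa-4)+2\sum_{i=1}^4\xi(2\kappa-2i).
\]
The assertion follows by induction.

b) Since $L$ is primitive, each $L\otimes\Z_p$ has a non-zero unimodular summand. This has two consequences. First, $L\otimes\Z_p$ has a reflection acting trivially on the discriminant group. By Witt's theorem over $\Z_p$, the special orthogonal group of $\Lambda\otimes\Z_p$ is therefore transitive on the embeddings of $P$ with saturated image. So \eqref{unif} identifies $Z^*(P)$ with the Shimura variety of $G_P$ of level $G_P(\A_f)\cap K$, which is the discriminant kernel of $L$. Second, $P^\vee/P\cong L^\vee/L$ can be generated by $d+1$ elements. Hence Lemma \ref{flat} applies to all $R\supset P$, and $\calC(R)$ is the sum of the closures of the $Z^*(R_1)$ with $R_1\supset R$. The formula follows by M\"obius inversion.
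\end{proof}

\begin{cor}\label{k3}
Let $j\equiv2\pmod4$ be positive and let $t\geq1$ be squarefree. Let $L$ be the sum of the even unimodular lattice of signature $(2j-2,2)$ and a lattice $\Z e$ with $Q(e)=t$. Then
\[
\frac{\hgt(\calX_L)}{\vol(\calX_L)}=-2\sum_{i=1}^{j}\xi(2i)+\frac12\sum_{p\mid t}\frac{p^{j}-1}{p^{j}+1}\log p .
\]
\end{cor}

\begin{proof}
Take $n=2j+6$ and $e\in E_8$, and let $P$ be the complement of $e$ in $E_8$. It has no proper even overlattice, so $\calC(P)=[\calX_L]$. Moreover $E_8=P(m,\mu)$, where $m=1/4t$ and $\mu$ generates $P^\vee/P$. By Lemma \ref{rec} we have $a(E_8,s)=a(P,s)\,e_P(m,\mu,s)$. By Siegel's theorem, $\zeta_P(m,\mu,u+\frac12)$ is a constant multiple of the product of the local densities of the equation
\[
tx^2+x+y_1z_1+\dots+y_uz_u=0.
\]
This equation is smooth over $\Z$, and its density is $1$ for $p\mid t$ and $1+p^{-u}$ otherwise. We compare Theorem \ref{main} for $E_8$ and for $P$, and find
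\[
h_{2j-2}-\frac{\hgt(\calX_L)}{\vol(\calX_L)}
=C-\frac{\log(4t)+H(j-\frac12)}2+\frac{\zeta'(j)}{\zeta(j)}-2\,\frac{\zeta'(2j)}{\zeta(2j)}+\sum_{p\mid t}\frac{\log p}{p^j+1}.
\]
The assertion follows from \eqref{fe} and Theorem \ref{volume}a.
\end{proof}

The case $j=10$ is the formula for K3 surfaces given in the introduction. For $j=2$ and $t=1$ we get the Siegel threefold considered in \cite{JP}. Its arithmetic volume divided by its volume is
\[
-2\,\frac{\zeta'(-1)}{\zeta(-1)}-2\,\frac{\zeta'(-3)}{\zeta(-3)}-\frac{17}{6}.
\]

\end{document}
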